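\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\renewcommand{\O}{\mathcal{O}}
\newcommand{\Ot}{\tilde{\mathcal{O}}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\outdeg}{\operatorname{outdeg}}
\newcommand{\indeg}{\operatorname{indeg}}
\newcommand{\ceil}[1]{\left\lceil #1 \right\rceil}

\title{Optimal Forest Partitions in Almost-Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A graph has arboricity $\Gamma$ if $\Gamma$ forests, but no fewer, suffice to cover its $m$ edges. Blumenstock and Fischer showed how to construct about $(1+\epsilon)\Gamma$ such forests in $\O(m\log n\log\Gamma\,\epsilon^{-1})$ time. It has since become possible to compute the value $\Gamma$, and a partition into $\Gamma+1$ forests, in $m^{1+o(1)}$ time. For a partition into exactly $\Gamma$ forests, the best general bound was $\min\{n^{2+o(1)},m^{4/3+o(1)}\}$, for simple graphs.

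We give a Las Vegas algorithm that constructs a partition into exactly $\Gamma$ forests in expected time $m^{1+o(1)}$. It allows parallel edges, and it also returns a dense subgraph that proves optimality. The algorithm is a reduction to maximum flow with polylogarithmic overhead. Its main new ingredient turns a partial solution into a small set of vertices that meets every large set with few outgoing edges.
\end{abstract}

\section{Introduction}
Let $G=(V,E)$ be a graph with $n$ vertices and $m$ edges. Its \emph{arboricity} $\Gamma$ is the least $k$ for which $E$ is a disjoint union of $k$ forests. A forest has at most $|X|-1$ edges inside a nonempty vertex set $X$, and Nash-Williams \cite{NW64} proved that this is the only obstruction:
\begin{align}\label{eq:nw}
\Gamma=\max_{X\subseteq V,\ |X|\geq 2}\ceil{\frac{|E[X]|}{|X|-1}},
\end{align}
where $E[X]$ is the set of edges with both ends in $X$. An arboricity algorithm is \emph{constructive} if it outputs the forests in addition to their number.

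Blumenstock and Fischer gave a constructive approximation scheme. Its guarantee is stated in terms of the maximum density $d^*=\max_{X\neq\emptyset}|E[X]|/|X|\leq\Gamma$.
\begin{theorem}[\cite{BF18}]\label{thm:bf}
Given a simple graph and $\epsilon>0$, a partition into at most $\ceil{(1+\epsilon)\ceil{(1+\epsilon)d^*}}$ forests is computable in $\O(m\log n\log\Gamma\,\epsilon^{-1})$ time. For fixed $\epsilon$, time $\O(m\log n)$ suffices.
\end{theorem}
Gholami et al.\ \cite{GHJ26} recently reduced the error to a single forest in $m^{1+o(1)}$ time. Removing that last forest has been much more expensive. Their exact algorithm, which is the fastest we know of, takes $\min\{n^{2+o(1)},m^{4/3+o(1)}\}$ time. We show that the error can be removed entirely in almost-linear time.

We start as Gabow's connectivity algorithm \cite{Gab95} does. After a root has been added, the task is to pack $k$ spanning trees, and they are built one after another. Gabow spends near-linear time on each tree. We instead double the number of trees, from $t$ to $2t$, for the price of polylogarithmically many maximum flows. This takes three steps.
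\begin{enumerate}
\item From the $t$ trees we compute \emph{nets}. These are small vertex sets that meet every large set with few outgoing edges.
\item The nets keep the subproblems of a recursive flow computation small. Its result is a compact representation of one flow of value $2t$ for every vertex. We call these flows \emph{guides}.
\item The guides steer random walks that find augmenting paths. While $j$ trees are missing, the walks for the next tree take $\Ot(m/j)$ steps, so all $t$ new trees together take $\Ot(m)$ steps.
\end{enumerate}
Here and below, $\Ot$ suppresses factors polylogarithmic in the size of the input.

\section{Paper Outline and Contributions}
Earlier work, including the techniques we borrow, is discussed in Section~\ref{sec:related}, and Section~\ref{sec:notation} fixes notation. Section~\ref{sec:root} recalls the reduction to a rooted packing problem. The three steps above are then treated in reverse order: the augmentations in Sections~\ref{sec:exchange} and~\ref{sec:walk}, the guides in Section~\ref{sec:guides}, and the nets in Section~\ref{sec:nets}. Section~\ref{sec:exact} combines them into our main theorem.
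\begin{theorem}\label{thm:main}
There is a randomized algorithm that, given a loopless graph with $m\geq1$ edges, possibly parallel, returns a partition of the edges into $\Gamma$ forests and a nonempty vertex set $X$ with $|E[X]|>(\Gamma-1)(|X|-1)$. The output is always correct. In expectation, the algorithm solves maximum flow problems with $\Ot(m)$ edges in total and spends $\Ot(m)$ further time. In particular, it can be implemented in expected time $m^{1+o(1)}$.
\end{theorem}
We add three remarks.
\begin{itemize}
\item The time bound also holds with high probability if the algorithm is restarted whenever it exceeds twice the bound on its expected runtime.
\item The same method computes the edge connectivity of an unweighted directed multigraph in expected time $m^{1+o(1)}$, with no probability of error (Corollary~\ref{cor:conn}).
\item Compared with Theorem~\ref{thm:bf}, exactness costs us randomization and a subpolynomial factor. If a fixed $\epsilon$ is acceptable, Theorem~\ref{thm:bf} remains faster.
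\end{itemize}

\section{Related Work}\label{sec:related}
Table~\ref{tab:runtimes} in Appendix~\ref{sec:table} compares the runtimes.

\paragraph*{Exact algorithms}
Edmonds' matroid partitioning algorithm \cite{Edm65} finds an optimal forest partition in polynomial time. Faster algorithms are due to Gabow and Westermann \cite{GW92} and to Gabow \cite{Gab98}, who obtained $\O(m^{3/2}\log(n^2/m))$. The more general problem of covering as many edges as possible by $k$ forests can be solved in $\Ot(m+(kn)^{3/2})$ time \cite{BMNT23,Qua23}, and Arkhipov and Kolmogorov \cite{AK24} solve it in almost-linear time for constant $k$. Gholami et al.\ \cite{GHJ26} obtain their bound for simple graphs by choosing between two algorithms. One applies Gabow's round-robin algorithm \cite{Gab95} and takes $m^{1+o(1)}+\O(m\Gamma\log n)$ time. The other deletes $\Ot(n/\Gamma)$ vertices and reinserts each with a minimum-cost flow.

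The \emph{value} of $\Gamma$ is already known to be computable in almost-linear time, even for weighted graphs. Cen et al.\ \cite{CFL25} reduce this problem to directed global minimum cut, for which Fleischmann et al.\ \cite{FLSW26} give an almost-linear Monte Carlo algorithm. This route does not produce the forests. See also \cite{CS26} for the related cut hierarchy. We use none of these algorithms.

\paragraph*{Approximation algorithms}
Greedy peeling gives at most $2\Gamma-1$ forests in linear time \cite{Epp94,AMZ97}. Blumenstock and Fischer \cite{BF18} prove Theorem~\ref{thm:bf} by turning $k$ pseudoforests into $k+1$ forests, starting from Kowalik's scheme \cite{Kow06}. They also obtain $\Gamma+2$ forests in $\O(m\log n\,\Gamma\log^*\Gamma)$ time. Quanrud \cite{Qua23} gives an approximation scheme based on push-relabel. The additive-one algorithm of \cite{GHJ26} speeds up the conversion of \cite{BF18} by choosing pseudoforests with few cycles.

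\paragraph*{Techniques}
The reduction in Section~\ref{sec:root} is known; see \cite{GHJ26} and the references there. Our packings are a slight relaxation of Gabow's complete intersections \cite{Gab95}. The idea of growing a new tree by searches that stay inside its components is also his. Orienting the trees towards the start of a search is familiar from pebble games \cite{ST09}. Our random walks are modeled on those of Goel, Kapralov and Khanna \cite{GKK13} for regular bipartite matching. As there, and as in the flow algorithm of Karger and Levine \cite{KL15}, the total work is a harmonic sum.

The recursion in Section~\ref{sec:guides} is Quanrud's \emph{shrink-wrapping} \cite{Qua25}. It is fast if every large set has many outgoing edges. Quanrud enforces this by adding artificial edges, as in \cite{CLN21}, which makes his result approximate. We enforce it by treating the vertices of a net as sinks, which loses nothing. Nets resemble detection sets \cite{Kle04,ALLS25}, but the size bounds for those grow with the size of the cuts, which we cannot afford. Our iterated construction is loosely inspired by iterated Radon points \cite{CEM96}. To our knowledge, this construction and the use of guides to drive Gabow's augmentations are new.

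\section{Notation and Preliminaries}\label{sec:notation}
Graphs have no loops, but may have parallel edges, each of which is listed in the input. Input graphs have no isolated vertices. A \emph{forest $k$-partition} is a partition of the edge set into $k$ forests, some of which may be empty. A \emph{witness against $k$} is a nonempty vertex set $X$ with $|E[X]|>k(|X|-1)$. It proves $\Gamma>k$.

Inequalities between vectors are componentwise. We write $x(X)=\sum_{v\in X}x(v)$, and $\chi_v$ is the unit vector at $v$.

The \emph{cost} of an algorithm is its runtime outside of maximum flow computations plus the total number of edges in its flow networks. All capacities will be positive integers of size $\O(m)$. Cost is converted into time by the following result.
\begin{theorem}[\cite{CKL22,BCK23}]\label{thm:flow}
In a directed network with $N$ edges and integer capacities at most $U$, where $U\geq2$, an integral maximum flow can be found deterministically in $N^{1+o(1)}\log U$ time.
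\end{theorem}

We store each forest both as a link-cut tree structure \cite{ST83} and as an Euler tour structure \cite{Tar97}. After $\O(n\log n)$ initialization time per forest, each of the following \emph{forest operations} takes $\O(\log n)$ amortized time: inserting an edge between two trees, deleting an edge, testing whether two vertices are in the same tree, finding the first edge on the path between two such vertices, setting the key of a vertex, and finding the smallest key in a tree.

We use the Chernoff bounds in the following form \cite[Theorem~1.1]{DP09}. If $Y$ is a sum of independent random variables with values in $[0,b]$ and $\mu=\mathbb{E}[Y]$, then
\begin{align}\label{eq:chernoff}
\Pr[Y<\mu/2]\leq e^{-\mu/(8b)}\qquad\text{and}\qquad\Pr[Y>\tau]\leq 2^{-\tau/b}\quad\text{for }\tau\geq6\mu.
\end{align}
Nonnegative constant summands of any size are allowed, since they can be split into pieces of size at most $b$.

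\section{Warm-Up: Adding a Root}\label{sec:root}
A \emph{rooted digraph} $D$ is a directed graph on a vertex set $V\mathbin{\dot\cup}\{r\}$ in which no edge leaves the root $r$. Let $d(v)$ be the outdegree of $v$ in $D$. For $X\subseteq V$, let $\vol(X)=\sum_{v\in X}d(v)$, and let $\delta(X)$ be the number of edges of $D$ that leave $X$. Then
\begin{align}\label{eq:delta}
\delta(X)=\vol(X)-|E[X]|.
\end{align}
We regard $D$ as a fixed orientation of its underlying undirected graph, and will consider other orientations of the same edges.

A \emph{$t$-packing} of $D$ consists of edge-disjoint undirected spanning trees $T_1,\dotsc,T_t$ of $V\cup\{r\}$ and an orientation of the remaining edges in which every $v\in V$ has outdegree $d(v)-t$. The remaining edges are called \emph{spare}. Their orientation need not agree with $D$.
\begin{lemma}\label{lem:cuts}
Direct all trees of a $t$-packing towards $r$. Then at most $\delta(X)$ tree edges leave any set $X\subseteq V$. In particular, $\delta(X)\geq t$ if $X\neq\emptyset$.
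\end{lemma}
\begin{proof}
Together with the spare edges, we have an orientation in which every $v\in V$ has outdegree $d(v)$. By \eqref{eq:delta}, exactly $\delta(X)$ of its edges leave $X$. If $X\neq\emptyset$, each tree contributes at least one of them.
\end{proof}

\begin{lemma}\label{lem:reduce}
Given a graph $G$ and $1\leq k\leq m$, we can find at cost $\O(m)$ a forest $k$-partition, a witness against $k$, or a rooted digraph $D$ with at most $2m$ edges and the following properties. A $k$-packing of $D$ yields a forest $k$-partition of $G$ in $\O(m)$ time, and every nonempty set $X$ with $\delta(X)<k$ is a witness against $k$.
\end{lemma}
\begin{proof}
Repeatedly delete vertices of degree at most $k$. A forest $k$-partition of what remains extends to $G$: restore the vertices in reverse order, and put the at most $k$ edges of each into different forests. If nothing remains, we are done. So assume that $G=(V,E)$ has minimum degree greater than $k$, and hence $k|V|\leq2m$.

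Build a network with a node for every edge and every vertex of $G$. The source is joined to each edge node with capacity $1$, each edge node to its two ends with capacity $2$, and each vertex to the sink with capacity $k$. An integral maximum flow assigns edges to their ends. Suppose some edge is unassigned, and let $X$ be the set of vertices reachable from the source in the residual network. Every vertex in $X$ is assigned $k$ edges. All of these, and the unassigned edge, lie in $E[X]$. So $X$ is a witness against $k$.

Otherwise, direct every edge away from the end it is assigned to. Add a root $r$, and add edges from each $v\in V$ to $r$ until $d(v)=k$. The resulting digraph $D$ has $k|V|$ edges. By \eqref{eq:delta}, $\delta(X)<k$ is equivalent to $|E[X]|>k(|X|-1)$. A $k$-packing of $D$ has no spare edges, so deleting $r$ from its trees leaves a forest $k$-partition.
\end{proof}

From now on, $D$ is a rooted digraph with $n=|V|$ and $M=\vol(V)$ edges. Up to the end of Section~\ref{sec:nets} we assume $d(v)\geq k\geq2$ for all $v\in V$, so that $kn\leq M$. We put $L=\ceil{\log_2M}$.

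\section{Exchanging Edges on Paths}\label{sec:exchange}
We first describe the intermediate states between a $c$-packing and a $(c+1)$-packing, where $c<k$. A \emph{partial packing of order $c$} consists of spanning trees $T_1,\dotsc,T_c$ and a forest $F$ on $V\cup\{r\}$, all edge-disjoint, and an orientation of the remaining, spare, edges. A component of $F$ that does not contain $r$ is \emph{open}. In every open component, one vertex is designated as the \emph{leader}. We require that a vertex $v\in V$ has $d(v)-c$ outgoing spare edges if it is a leader, and $d(v)-c-1$ otherwise.

Thus a $c$-packing is a partial packing with $F=\emptyset$, and a partial packing without open components is a $(c+1)$-packing. We keep the outgoing spare edges of each vertex in an array, with constant time for insertion, deletion and access.

Let $C$ be the vertex set of an open component, and let $z$ be its leader. We define an orientation $H_z$ of all edges. Spare edges keep their direction. The trees $T_1,\dotsc,T_c$ and the tree of $F$ on $C$ are directed towards $z$. The other edges of $F$ do not touch $C$, and are directed arbitrarily. Then
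\begin{align}\label{eq:hz}
\outdeg_{H_z}(z)=d(z)-c,\qquad\outdeg_{H_z}(v)=d(v)\quad\text{for }v\in C\setminus\{z\}.
\end{align}
We never write $H_z$ down. Any particular outgoing edge of a vertex in $C$ is available through one array access or one forest operation.

\begin{lemma}\label{lem:exchange}
Let $z=v_0,e_1,v_1,\dotsc,e_h,v_h$ be a directed path in $H_z$ with $h\geq1$ and $v_0,\dotsc,v_{h-1}\in C$. With $\O(h)$ forest operations and $\O(h)$ further time, we can obtain a partial packing of order $c$ in which $z$ is not a leader and the following holds.
\begin{enumerate}
\item If $v_h\in C$, then $C$ is still a component of $F$, and $v_h$ is its leader.
\item If $v_h\notin C$, then $C$ has been merged with the component of $v_h$.
\end{enumerate}
All other leaders, and the vertex sets of all other components, are unchanged.
\end{lemma}
\begin{proof}
Make a second copy of $e_h$. In the first case, add it as a spare edge directed away from $v_h$. In the second case, add it to $F$. We now run through a decreasing sequence of indices $a$, starting with $a=h$, and maintain two invariants.
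\begin{enumerate}
\item[(I1)] The current structure is a partial packing as required by the lemma, except that $e_a$ occurs twice and $z$ has one outgoing spare edge too many.
\item[(I2)] For every $b\leq a$, the original copy of $e_b$ is still in its original place. If it is spare, it is directed away from $v_{b-1}$. If it is in a forest, it is the first edge on the path from $v_{b-1}$ to $z$ in that forest.
\end{enumerate}
Both hold at the start. In the step for index $a$, we delete the original copy of $e_a$.

Suppose this copy was spare. If $a=1$, then $z$ has lost its extra edge and we are done. If $a>1$, then $v_{a-1}$ has lost an outgoing spare edge. Add a second copy of $e_{a-1}$ as a spare edge directed away from $v_{a-1}$. The invariants now hold for the index $a-1$.

Suppose instead that it was in a forest $T\in\{T_1,\dotsc,T_c,F\}$. The tree of $T$ that contained $C$ has fallen into two parts. Let $K$ be the part without $z$. By (I2), $v_{a-1}\in K$. Let $b\leq a$ be the smallest index such that $e_b$ was originally in $T$ and $v_{b-1}\in K$. Since $v_0\notin K$, we have $b\geq2$, and there is a largest index $a'\in\{1,\dotsc,b-1\}$ with $v_{a'-1}\notin K$. Then $v_{a'}\in K$ and $v_{a'-1}\in C\setminus K$, so $e_{a'}$ joins the two parts. Add a second copy of $e_{a'}$ to $T$. This restores the vertex sets of the components of $T$, so (I1) holds for $a'$. If $b'\leq a'$ and $e_{b'}$ was originally in $T$, then $v_{b'-1}\notin K$ by the choice of $b$. Hence the path from $v_{b'-1}$ to $z$ in $T$ has not changed. No other forest was touched, so (I2) holds for $a'$ as well.

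To find $b$ quickly, we set keys before the first step. For every forest edge $e_b$ of the path, $v_{b-1}$ gets key $b$ in the forest that contains $e_b$. All other keys are infinite. Then $b$ is the smallest key in $K$. We find $a'$ by trying $b-1,b-2,\dotsc$, which takes at most $a-a'$ connectivity tests. These numbers sum to at most $h$. At the end, the keys are reset.
\end{proof}

\section{Finding the Exchange Path Fast}\label{sec:walk}
A graph search would find a path for Lemma~\ref{lem:exchange} after inspecting up to $\vol(C)$ edges. We want to inspect far fewer edges while many trees are still missing.

Let $Z\subseteq V$ and $z\in V\setminus Z$. A \emph{$q$-guide from $z$ to $Z$} is a set $P$ of edges, directed as in $D$, such that
\begin{align*}
\outdeg_P(z)-\indeg_P(z)\geq q\qquad\text{and}\qquad\outdeg_P(v)\geq\indeg_P(v)\quad\text{for all }v\in V\setminus Z.
\end{align*}
An example is a union of $q$ edge-disjoint paths from $z$ to $Z\cup\{r\}$. The definition refers only to $D$, so a guide stays valid however the packing changes.

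\begin{lemma}\label{lem:walk}
Let $z$ be the leader of an open component $C$ in a partial packing of order $c$. Let $P$ be a $q$-guide from $z$ to $Z$, where $q>c$, and put $Y=C\setminus Z$. There is a random walk that finds a directed path in $H_z$ that starts at $z$ and has exactly its last vertex outside $Y$. The expected number of steps is at most $\vol(C)/(q-c)$. Each step needs $\O(1)$ forest operations and one test of membership in $P$.
\end{lemma}
\begin{proof}
Let $D_P$ be obtained from $D$ by reversing $P$. In $D_P$, every $v\in Y$ has outdegree at most $d(v)$, and $z$ has outdegree at most $d(z)-q$. Call an edge \emph{useful} if $H_z$ and $D_P$ direct it differently. Let $g^+(v)$ and $g^-(v)$ be the numbers of useful edges that leave and enter $v$ in $H_z$. By \eqref{eq:hz}, every $v\in Y$ satisfies
\begin{align}\label{eq:useful}
g^+(v)-g^-(v)=\outdeg_{H_z}(v)-\outdeg_{D_P}(v)\geq(q-c)\chi_z(v).
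\end{align}

The walk starts at $z$ and stops when it leaves $Y$. Give each $v\in Y$ exactly $d(v)$ slots that hold its outgoing edges in $H_z$; at $z$, exactly $c$ slots are empty. In one step, the walk picks a slot of its current vertex uniformly at random. If the slot holds a useful edge, the walk follows it. Otherwise it stays where it is.

Let $Q$ be the transition matrix restricted to $Y\times Y$, and view $d$ as a row vector on $Y$. For $v\in Y$ we have $(dQ)(v)\leq d(v)-g^+(v)+g^-(v)$. So \eqref{eq:useful} gives $(q-c)\chi_z\leq d-dQ$. Multiplying by the nonnegative matrix $Q^j$ and summing yields, for every $J$,
\begin{align*}
(q-c)\sum_{j=0}^{J-1}\chi_zQ^j\leq d-dQ^J\leq d.
\end{align*}
The entries of $\chi_zQ^j$ sum to the probability that the walk takes more than $j$ steps. Hence the expected number of steps is at most $\vol(Y)/(q-c)$. The path is found by going back from the last vertex along the edges through which the vertices were first reached.
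\end{proof}

We will not compute guides that lead all the way to the root. Instead, leadership is handed on along a sequence of vertex sets. A \emph{$q$-guide system} consists of sets $Z_0,\dotsc,Z_L\subseteq V$ with $Z_0=\emptyset$ and $Z_L=V$ and, for every $\ell\geq1$ and $z\in Z_\ell\setminus Z_{\ell-1}$, a $q$-guide from $z$ to $Z_{\ell-1}$. The sets need not be nested. The guides are stored implicitly, and a membership test has to take $\O(L^2)$ time.

\begin{lemma}\label{lem:grow}
Given a $t$-packing and a $q$-guide system with $t<q\leq k$, a $q$-packing can be computed in expected time $\Ot(M)$.
\end{lemma}
\begin{proof}
For $c=t,\dotsc,q-1$, we turn the current $c$-packing into a $(c+1)$-packing. Start with $F=\emptyset$. While there are open components, choose one of smallest volume, say $C$. Let $z$ be its leader, and let $\ell\geq1$ be the smallest index with $z\in Z_\ell$. Apply Lemma~\ref{lem:walk} with the guide from $z$ to $Z_{\ell-1}$, and apply Lemma~\ref{lem:exchange} to the resulting path. Either $C$ is merged with another component, or it gets a leader in $Z_{\ell-1}$ and we repeat with a smaller index. Since $Z_0=\emptyset$, the merge happens after at most $L$ walks.

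Every merge lowers the number $N$ of open components by one, and the chosen component has $\vol(C)\leq M/N$. The bound of Lemma~\ref{lem:walk} holds for every partial packing. So the expected number of steps of all walks is at most
\begin{align*}
\sum_{c=t}^{q-1}\sum_{N=1}^{n}\frac{LM}{N(q-c)}=\O(ML^3).
\end{align*}
A step takes $\O(L^2)$ amortized time, and no path is longer than the walk that found it. Initializing the forests and keeping the components in a priority queue takes $\O(qnL)=\O(ML)$ time.
\end{proof}

\section{Computing Guides from Nets}\label{sec:guides}
A set $Z\subseteq V$ is a \emph{$\beta$-net} if
\begin{align*}
\vol(X)\leq\beta\,\delta(X)\qquad\text{for all }X\subseteq V\setminus Z.
\end{align*}
In the terminology of \cite{Qua25}, contracting $Z$ into the root makes the reversed graph $(1/\beta)$-conditioned. The next proof uses the shrink-wrapping recursion of that paper. We add the observation that the flows along a branch of the recursion fit together to form a guide.

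\begin{lemma}\label{lem:guides}
Let $Z$ be a $\beta$-net, let $A\subseteq V\setminus Z$, and let $1\leq q\leq k$. At cost $\Ot(M+\beta q|A|)$, we can find either a nonempty set $X\subseteq V$ with $\delta(X)<q$, or a $q$-guide from every $z\in A$ to $Z$, with membership tests in $\O(L^2)$ time. The algorithm does not need to know $\beta$.
\end{lemma}
\begin{proof}
Assume $A\neq\emptyset$. A call of the recursion receives sets $\emptyset\neq B\subseteq S\subseteq V\setminus Z$. The first call has $B=A$ and $S=V\setminus Z$.

The network of a call contains the edges of $D$ with tail in $S$, with capacity $1$. All vertices outside $S$ are contracted into the sink. A source is joined to every vertex of $B$ with capacity $q$. Compute an integral maximum flow $f$, and let $S'$ be the set of vertices of $S$ that are reachable from the source in the residual network. Then:
\begin{enumerate}
\item[(a)] Every edge of $D$ that leaves $S'$ carries flow, and no edge from $S\setminus S'$ to $S'$ does.
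\item[(b)] Every vertex of $B\setminus S'$ receives $q$ units from the source.
\end{enumerate}
By (a), $\delta(S')$ equals the amount that the source sends into $S'$. In particular, $\delta(S')\leq q|B|$.

We say that the vertices of $B\setminus S'$ are \emph{served} by the call. If $B=\{z\}$ and $z\in S'$, then the only edge leaving the source is not saturated. In this case $\delta(S')<q$, and we stop and return $S'$. In all other cases, split $B\cap S'$ into two parts of size at most $\ceil{|B|/2}$, and make the call $(B',S')$ for each nonempty part $B'$.

The recursion has depth $\O(L)$, and the sets $B$ at any one depth are disjoint. The network of a call has at most $2\vol(S)$ edges. Since $Z$ is a $\beta$-net, each of the at most two children of the call has $\vol(S')\leq\beta q|B|$. So all networks together have $\O(M+L\beta q|A|)$ edges. Every call stores $S$ and the edges that carry flow in sorted arrays, as well as a pointer to its parent. This proves the bound on the cost.

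If no set is returned, every $z\in A$ is served by some call. Let $S_0\supseteq\dotsb\supseteq S_h$ and $f_0,\dotsc,f_h$ be the sets $S$ and the flows on the branch from the first call to that call, and put $S_{h+1}=\emptyset$. Define $P$ as follows. An edge with tail in $S_j\setminus S_{j+1}$ belongs to $P$ if and only if it carries flow in $f_j$. Edges with tail outside $S_0$ do not belong to $P$. A membership test takes $\O(L)$ binary searches.

To see that $P$ is a guide, let $v\in V\setminus Z$, say $v\in S_j\setminus S_{j+1}$. The edges of $P$ that leave $v$ are exactly those used by $f_j$. Now let $(u,v)\in P$ with $u\in S_i\setminus S_{i+1}$. If $i<j$, then the edge goes from $S_i\setminus S_{i+1}$ to $S_{i+1}$ and carries flow in $f_i$, which contradicts (a). If $i=j$, it carries flow in $f_j$ by definition. If $i>j$, it leaves $S_{j+1}$, so it carries flow in $f_j$ by (a). Therefore $\outdeg_P(v)-\indeg_P(v)$ is at least the amount that $v$ receives from the source in $f_j$. This amount is nonnegative. For $v=z$ we have $j=h$, and the amount is $q$ by (b).
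\end{proof}

\section{Computing Nets from Packings}\label{sec:nets}
A small uniform sample is not a good net. For example, let one vertex have $t$ edges to the root, and let every other vertex have $t$ edges to this one. A small sample probably misses the center, and then only $t$ edges leave the set of all unsampled vertices of $V$.

We use the trees that we already have to find a better distribution. We place a load on the vertices and push it towards the root in each tree, with capacity one per edge. Whatever does not fit stays behind as overflow. The overflow is averaged over the trees, doubled, and pushed again. After $L$ rounds we sample according to the resulting load.

\begin{lemma}\label{lem:net}
Let a $t$-packing be given, where $t$ is a power of two, and let $0\leq\ell\leq L$ be an integer. In $\Ot(M)$ time we can compute a random set $Z\subseteq V$ with $\mathbb{E}[|Z|]=\O(2^\ell L)$ that, with probability at least $1-1/M$, is a $\beta_\ell$-net for
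\begin{align*}
\beta_\ell=24L\,2^{L-\ell}/t.
\end{align*}
\end{lemma}
\begin{proof}
Direct the trees $T_1,\dotsc,T_t$ towards $r$. Loads are vectors on $V\cup\{r\}$.

\emph{The algorithm.} Let $x_0(v)=2^{\ell-L}d(v)$ for $v\in V$ and $x_0(r)=0$. For $s=1,\dotsc,L$ and $i=1,\dotsc,t$, compute from the leaves upwards the amount that is present at $v$,
\begin{align*}
a_{s,i}(v)=x_{s-1}(v)+\sum_{w\text{ child of }v\text{ in }T_i}\min\{1,a_{s,i}(w)\}.
\end{align*}
The overflow is $o_{s,i}(v)=\max\{0,a_{s,i}(v)-1\}$ for $v\in V$, and $o_{s,i}(r)=a_{s,i}(r)$. The next load is
\begin{align*}
x_s=\frac2t\sum_{i=1}^to_{s,i}.
\end{align*}
Let $\Lambda=24L$. Put every $v\in V$ into $Z$ independently with probability
\begin{align*}
p(v)=\min\bigl\{1,\ \Lambda\,2^{-L}(x_L(v)+1)\bigr\}.
\end{align*}
This takes $\O(Ltn)=\O(LM)$ arithmetic operations. All numbers are dyadic rationals with $\O(L^2)$ bits, so both the computation and the sampling can be done exactly in $\Ot(M)$ time.

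The entries of $o_{s,i}$ have the same sum as those of $x_{s-1}$. Hence $2^{-L}x_L(V)\leq x_0(V)\leq2^\ell$. As $n\leq2^L$, we get $\mathbb{E}[|Z|]\leq\Lambda(2^\ell+1)$.

The rest of the proof is analysis only. We show that, with the stated probability, at least half of the load $x_0(v)$ of every vertex can be routed to $Z\cup\{r\}$ with flow $\O(L/t)$ per tree edge.

\emph{Tracing overflow back in one tree.} Fix $s$ and $i$, and write $a=a_{s,i}$. Let $y\geq0$ be a vector whose support is contained in that of $o_{s,i}$. Process $T_i$ from the root downwards. A vertex $v$ holds an amount $b(v)$, namely $y(v)$ plus what it receives from its parent. It keeps $b(v)\,x_{s-1}(v)/a(v)$, and passes $b(v)\min\{1,a(w)\}/a(v)$ to each child $w$. These shares sum to $b(v)$. (If $a(v)=0$, then $b(v)=0$ and all shares are zero.)

Let $R_{s,i}y$ be the vector of the amounts kept, and let $f_{s,i}y$ be the vector of the amounts passed along the edges. Both depend linearly and monotonically on $y$. Read in the direction of the root, $f_{s,i}y$ is a flow whose net outflow at the vertices is $R_{s,i}y-y$. We need two facts.
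\begin{enumerate}
\item[(i)] We have $R_{s,i}o_{s,i}=x_{s-1}$ and $f_{s,i}o_{s,i}\leq1$. Indeed, for $y=o_{s,i}$, induction from the root gives $b=a$.
\item[(ii)] If $v\in V$ and $o_{s,i}(v)>0$, then $R_{s,i}\chi_v\leq x_{s-1}$, and this vector is zero at $r$. Indeed, for $y=\chi_v$ we have $b(v)=1<a(v)$, the inequality $b\leq a$ passes from a vertex to its children, and $b$ is zero outside the subtree of $v$.
\end{enumerate}

\emph{Tracing back one round.} For every $v$ with $x_s(v)>0$, define the convex combinations
\begin{align*}
R_s\chi_v=\sum_{i}\frac{2\,o_{s,i}(v)}{t\,x_s(v)}\,R_{s,i}\chi_v,\qquad
f_s\chi_v=\sum_{i}\frac{2\,o_{s,i}(v)}{t\,x_s(v)}\,f_{s,i}\chi_v,
\end{align*}
where the sums run over all $i$ with $o_{s,i}(v)>0$. Extend both maps linearly to vectors $y\geq0$ whose support is contained in that of $x_s$. Then $f_sy$ is a flow on the tree edges with net outflow $R_sy-y$. The vector $R_sy$ has the same sum as $y$, and its support is contained in that of $x_{s-1}$. Since the trees are edge-disjoint, (i) gives
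\begin{align}\label{eq:round}
R_sx_s=2x_{s-1}\qquad\text{and}\qquad f_sx_s\leq2/t.
\end{align}
Call $y$ \emph{$s$-small} if $0\leq y\leq x_s$, $y(r)=0$ and $y(V)\leq1$. We claim that
\begin{align}\label{eq:small}
\text{if $y$ is $s$-small, then $R_sy$ is $(s-1)$-small and $f_sy\leq2/t$.}
\end{align}
By (ii), $R_sy\leq y(V)\,x_{s-1}\leq x_{s-1}$ and $(R_sy)(r)=0$, which proves the first part. The second follows from \eqref{eq:round} by monotonicity. The point of \eqref{eq:small} is that a small vector does not pick up the factor $2$ in \eqref{eq:round}.

\emph{Tracing back all rounds.} Put
\begin{align*}
Ry=R_1\dotsm R_Ly,\qquad fy=\sum_{s=1}^Lf_sR_{s+1}\dotsm R_Ly.
\end{align*}
By telescoping, $fy$ is a flow with net outflow $Ry-y$. For $\nu=2^{-L}x_L$, equation \eqref{eq:round} gives $R_{s+1}\dotsm R_L\nu=2^{-s}x_s$, and therefore
\begin{align}\label{eq:mean}
R\nu=x_0\qquad\text{and}\qquad f\nu\leq\sum_{s=1}^L2^{-s}\cdot\frac2t\leq\frac2t.
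\end{align}
For an $L$-small vector $y$, repeated use of \eqref{eq:small} gives
\begin{align}\label{eq:term}
Ry\leq x_0\qquad\text{and}\qquad fy\leq2L/t.
\end{align}

\emph{Sampling.} Let $p(r)=1$, and consider the random vector
\begin{align*}
\hat y=\sum_{v\in Z\cup\{r\}}\frac{\nu(v)}{p(v)}\,\chi_v.
\end{align*}
Its expectation is $\nu$. The contributions of the vertices are independent, and those with $p(v)=1$ are constant. If $p(v)<1$, the contribution of $v$ is zero or
\begin{align*}
\frac1\Lambda\cdot\frac{x_L(v)}{x_L(v)+1}\,\chi_v,
\end{align*}
which is $1/\Lambda$ times an $L$-small vector.

Let $u\in V$. By \eqref{eq:mean} and \eqref{eq:term}, $(R\hat y)(u)$ has expectation $x_0(u)>0$, and its nonconstant summands are at most $x_0(u)/\Lambda$. By \eqref{eq:chernoff}, it is smaller than $x_0(u)/2$ with probability at most $e^{-\Lambda/8}\leq2^{-3L}$. Next, let $e$ be a tree edge. Then $(f\hat y)(e)$ has expectation at most $2/t$, and its nonconstant summands are at most $2L/(t\Lambda)=1/(12t)$. By \eqref{eq:chernoff}, it exceeds $12L/t$ with probability at most $2^{-144L}$. There are $n+tn\leq2M$ such events. So with probability at least $1-2M\cdot2^{-3L}\geq1-1/M$, none of them occurs.

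In that case, let $X\subseteq V\setminus Z$. Since $\hat y(X)=0$, the net outflow of $f\hat y$ from $X$ is $(R\hat y)(X)\geq x_0(X)/2$. By Lemma~\ref{lem:cuts}, at most $\delta(X)$ tree edges leave $X$. Hence
\begin{align*}
2^{\ell-L}\vol(X)/2=x_0(X)/2\leq12L\,\delta(X)/t,
\end{align*}
that is, $\vol(X)\leq\beta_\ell\,\delta(X)$.
\end{proof}

\section{The Exact Arboricity Algorithm}\label{sec:exact}
The quality of the nets depends on the number $t$ of trees that we have. It suffices for guides of value $2t$, so we proceed by doubling.

\begin{theorem}\label{thm:packing}
Given a rooted digraph with $M$ edges and an integer $k\geq1$, we can find at expected cost $\Ot(M)$ either a $k$-packing or a nonempty set $X\subseteq V$ with $\delta(X)<k$.
\end{theorem}
\begin{proof}
If $d(v)<k$ for some $v\in V$, return $\{v\}$. Search backwards from $r$ in $D$. If some vertices cannot reach $r$, they form a set $X$ with $\delta(X)=0$. Otherwise the search tree, with the other edges directed as in $D$, is a $1$-packing.

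Now suppose we have a $t$-packing, where $t<k$ is a power of two, and let $q=\min\{2t,k\}$. Put $Z_0=\emptyset$ and $Z_L=V$. For $0<\ell<L$, compute $Z_\ell$ by Lemma~\ref{lem:net}. For $\ell=1,\dotsc,L$, apply Lemma~\ref{lem:guides} with $Z=Z_{\ell-1}$ and $A=Z_\ell\setminus Z_{\ell-1}$. If one of these applications finds a set $X$ with $\delta(X)<q\leq k$, return it. Otherwise we have a $q$-guide system, and Lemma~\ref{lem:grow} yields a $q$-packing. Correctness does not depend on the quality of the nets.

It remains to bound the cost of the applications of Lemma~\ref{lem:guides}. By Lemma~\ref{lem:cuts}, every subset of $V$ is an $(M/t)$-net. In particular, $Z_0$ is a $\beta_0$-net. Also $|Z_L|\leq2^L$. So for every $\ell\geq1$, we have $\mathbb{E}[|Z_\ell|]=\O(2^\ell L)$, and $Z_{\ell-1}$ fails to be a $\beta_{\ell-1}$-net with probability at most $1/M$. If it fails, we use $\beta=M/t$ and $|A|\leq n$. As $q\leq2t$, the expected cost for index $\ell$ is
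\begin{align*}
\Ot\Bigl(M+\beta_{\ell-1}\,q\,\mathbb{E}[|Z_\ell|]+\frac1M\cdot\frac Mt\,qn\Bigr)=\Ot(M+2^LL^2+n)=\Ot(M).
\end{align*}
There are $L$ indices $\ell$, and we reach $q=k$ after $\ceil{\log_2k}\leq L$ doublings.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For any $1\leq k\leq m$, Lemma~\ref{lem:reduce} and Theorem~\ref{thm:packing} produce a forest $k$-partition or a witness against $k$ at expected cost $\Ot(m)$. The ends of any edge are a witness against $0$, and a forest $m$-partition is trivial. A binary search with $\O(\log m)$ tests therefore ends with a forest $k$-partition and a witness against $k-1$ for the same $k$. Together they show $k=\Gamma$.

The expected total cost is $\Ot(m)$. Every flow network has $N=\O(m)$ edges and capacities $\O(m)$, so Theorem~\ref{thm:flow} solves it in $N\cdot m^{o(1)}$ time. The expected runtime is thus $m^{1+o(1)}$.
\end{proof}

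Theorem~\ref{thm:packing} does not require all outdegrees to equal $k$, which gives a second application. The algorithm of \cite{FLSW26} achieves the following time bound even for weighted graphs, but it may err with small probability.
\begin{corollary}\label{cor:conn}
A minimum cut of an unweighted directed multigraph with $m$ edges can be computed by a Las Vegas algorithm in expected time $m^{1+o(1)}$.
\end{corollary}
\begin{proof}
Fix a vertex $r$. For every nonempty proper vertex subset, either the set or its complement avoids $r$. So it suffices to minimize $\delta(X)$ over nonempty sets $X\not\ni r$, once in the graph and once in its reverse. In each case, delete the edges leaving $r$ and run a binary search with Theorem~\ref{thm:packing}. It ends with a $k$-packing and a nonempty set $X$ with $\delta(X)\leq k$. By Lemma~\ref{lem:cuts}, this set is optimal.
\end{proof}

\section{Conclusion and Outlook}
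Up to polylogarithmic factors, an optimal forest partition is no harder to compute than a maximum flow. This closes the polynomial gap between constructing $\Gamma+1$ forests and constructing $\Gamma$ forests. A near-linear maximum flow algorithm would make our algorithm near-linear as well.

We use randomness to sample the nets and to find the paths, and we do not know whether a deterministic algorithm can be as fast. Two related problems are also not settled by our proofs. The first is to cover as many edges as possible by $k<\Gamma$ forests in almost-linear time, for arbitrary $k$. The second is to pack arborescences in almost-linear time; our trees need not respect the directions of $D$. Finally, it would be useful to replace the general maximum flows by simpler combinatorial routines.

\appendix
\section{Table of Runtimes}\label{sec:table}
\begin{table}[h]
\centering
\caption{Selected arboricity algorithms, with runtimes for simple graphs. The bound in the last row also holds for multigraphs.}\label{tab:runtimes}
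\medskip
\begin{tabular}{lll}
\toprule
Runtime & Number of forests constructed & Reference\\
\midrule
$\O(m)$ & at most $2\Gamma-1$ & \cite{Epp94,AMZ97}\\
$\O(m\log n\log\Gamma\,\epsilon^{-1})$ & at most $\ceil{(1+\epsilon)\ceil{(1+\epsilon)d^*}}$ & \cite{BF18}\\
$\O(m\log n\,\Gamma\log^*\Gamma)$ & at most $\Gamma+2$ & \cite{BF18}\\
$m^{1+o(1)}$ & at most $\Gamma+1$ & \cite{GHJ26}\\
$m^{1+o(1)}$, Monte Carlo & none (value of $\Gamma$ only) & \cite{CFL25,FLSW26}\\
\midrule
$\O(m^{3/2}\log(n^2/m))$ & $\Gamma$ & \cite{Gab98}\\
$m^{1+o(1)}+\O(m\Gamma\log n)$ & $\Gamma$ & \cite{Gab95,GHJ26}\\
$\min\{n^{2+o(1)},m^{4/3+o(1)}\}$ & $\Gamma$ & \cite{GHJ26}\\
$m^{1+o(1)}$, Las Vegas & $\Gamma$ & Theorem~\ref{thm:main}\\
\bottomrule
\end{tabular}
\end{table}

\end{document}
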